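\documentclass[a4paper]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,mathtools,esint,enumitem}
\usepackage[hidelinks]{hyperref}
\numberwithin{equation}{section}
\newcommand{\D}{\mathrm{D}}
\renewcommand{\d}{\,\mathrm{d}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\N}{\mathcal{N}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dist}{dist}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{corollary}[theorem]{Corollary}

\begin{document}

\title[Error control for degenerate Isaacs equations]
{Stability and error control of monotone approximations to degenerate Isaacs equations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
This paper proves rates of convergence for monotone discretizations of second-order Isaacs equations that are neither convex nor uniformly elliptic. Every stable, monotone, and consistent scheme converges in the $L^\infty$ norm at least with a logarithmic rate. The rate is algebraic for stationary and time-dependent problems in two space dimensions, and in any dimension under a Cordes condition that permits degeneracy. The main tool is a version of the Crandall--Ishii theorem on sums in which the test functions touch on balls of an explicit radius. It leads to a stability estimate that involves no ellipticity constant and to a~posteriori error bounds for inexact discrete solutions.
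\end{abstract}

\maketitle

\section{Introduction}

\subsection*{Overview}
Let $2\le d\le n$ and let $\Omega\subset\R^n$ be open; the case $\Omega=\R^n$ is allowed. The Isaacs equation seeks a viscosity solution $u$ to
\begin{equation}\label{eq:pde}
F(x,u,\nabla u,\D^2u)=0\text{ in }\Omega\quad\text{and}\quad u=g\text{ on }\partial\Omega
\end{equation}
with the operator
\[
F(x,s,p,M)\coloneqq\inf_\alpha\sup_\beta\big(-A^{\alpha\beta}(x):M'-b^{\alpha\beta}(x)\cdot p+c^{\alpha\beta}(x)s-f^{\alpha\beta}(x)\big).
\]
The control sets are arbitrary, and the order of $\inf$ and $\sup$ may be reversed. The matrix $M'$ is the upper left $d\times d$ block of $M$, so the diffusion acts in the first $d$ variables. For a time-dependent problem, time is one of the other $n-d$ variables. Write $L^{\alpha\beta}\varphi\coloneqq-A^{\alpha\beta}:(\D^2\varphi)'-b^{\alpha\beta}\cdot\nabla\varphi+c^{\alpha\beta}\varphi$. We fix $0<\theta\le1$ and assume the following, uniformly in $\alpha$ and $\beta$.
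\begin{enumerate}
\item[(A1)] $A^{\alpha\beta}=\sigma^{\alpha\beta}(\sigma^{\alpha\beta})^\top$. The functions $\sigma^{\alpha\beta}:\R^n\to\R^{d\times m}$ and $b^{\alpha\beta}$ are bounded and Lipschitz continuous. The functions $c^{\alpha\beta}\ge0$ and $f^{\alpha\beta}$ are bounded and $\theta$-H\"older continuous.
\item[(A2)] There is a bounded Lipschitz function $0\le\psi\in C^2(\R^n)$ with $L^{\alpha\beta}\psi\ge1$ in $\Omega$.
\end{enumerate}
Condition (A2) holds if $c^{\alpha\beta}\ge c_0>0$. It also holds if $\Omega$ is bounded and $\tr A^{\alpha\beta}\geq1$, $b^{\alpha\beta}=0$. No lower bound on the eigenvalues of $A^{\alpha\beta}$ is imposed.

Barles and Souganidis \cite{BS} showed that stable, monotone, and consistent schemes converge whenever the equation has a comparison principle. Their argument rests on compactness and gives no rate. For second-order equations, rates are known under one of two structural hypotheses; see the survey \cite{NSZ}.

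The first is convexity. For degenerate Hamilton--Jacobi--Bellman (HJB) equations, a subsolution can be mollified, and this leads to the algebraic rates of Krylov \cite{K00,K05} and of Barles and Jakobsen \cite{BJ}. The Monge--Amp\`ere equation belongs to this class \cite{FJ}. For that equation, Gallistl and Tran \cite{GT} obtained $L^\infty$ stability estimates that do not depend on the ellipticity constant of a regularization, and derived guaranteed error bounds from them. Their proof uses the convexity through the subadditivity of the HJB operator.

The second hypothesis is uniform ellipticity. Caffarelli and Souganidis \cite{CS} obtained an algebraic rate without convexity; see \cite{Tu,K15,SZ} for extensions. The exponent comes from regularity theory and depends on the ellipticity constants.

Without both hypotheses, error bounds are available for a class of problems in one space dimension \cite{J04} and for problems whose nonconvexity is of obstacle type \cite{J06,BMZ}. We are not aware of any rate for the general equation \eqref{eq:pde}, even for constant diffusion matrices in the plane.

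\subsection*{Contributions of this paper}
This paper removes both hypotheses. The rate depends on whether the condition
\begin{equation}\tag{C}\label{eq:C}
(d-1)|A^{\alpha\beta}(x)|^2\le(\tr A^{\alpha\beta}(x))^2\quad\text{for all }\alpha,\beta,x
\end{equation}
holds. This is the limiting case of the Cordes condition \cite{MPS,SS}. It is \emph{automatically satisfied for $d=2$}. In any dimension it admits degenerate matrices such as $0$ and $I-\xi\otimes\xi$ with $|\xi|=1$. For $0<r\le1/e$, set
\begin{equation}\label{eq:omega}
\omega(r)\coloneqq\begin{cases}r^{1/(2d+6)}&\text{if \eqref{eq:C} holds},\\ |\log r|^{-1/(3d+6)}&\text{otherwise.}\end{cases}
\end{equation}
Consider any stable monotone scheme with stencil radius $r$ and with consistency error $\tau$ on quadratic polynomials. If $u\in C^{0,\theta}(\overline\Omega)$ and a barrier exists at $\partial\Omega$, then Theorem~\ref{thm:rate} bounds the error of the discrete solution $u_h$ on the set of nodes $\N$ by
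\begin{equation}\label{eq:main}
\|u-u_h\|_{L^\infty(\N)}\le C\big(\omega(r)+\sqrt\tau\big)^\theta.
\end{equation}
For example, a monotone finite difference scheme with a fixed stencil converges with order at least $1/10$ to a Lipschitz solution in two space dimensions, however degenerate and nonconvex the equation is. For $\Omega=\R^n$ and Lipschitz coefficients with $c^{\alpha\beta}\ge c_0>0$, the H\"older regularity is automatic, so no assumption on $u$ remains.

The estimate \eqref{eq:main} follows from a stability estimate (Theorem~\ref{thm:stab}) that carries the approach of \cite{GT} over to nonconvex operators: it involves no ellipticity constant and it controls the error of inexact discrete solutions (Theorem~\ref{thm:apost}).

The obstacle to such an estimate lies in the theorem on sums \cite{CI,CIL}, on which the comparison principle is based. That theorem provides test functions that touch on infinitesimal neighbourhoods, whereas a scheme requires touching on a whole stencil. Theorem~\ref{thm:sums} provides touching on balls of an explicit radius. In general this radius is exponentially small in the tolerance. Under \eqref{eq:C} it is polynomial.

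We do not claim that the exponents in \eqref{eq:omega} are optimal. Whether the logarithm can be replaced by a power for $d\ge3$ without \eqref{eq:C} is left open.

\subsection*{Outline}
We use the Alexandrov--Bakelman--Pucci principle in the following form, which goes back to Jensen \cite{Je}; cf.\ \cite[Lemma A.3]{CIL}. Throughout, $B_r(z)$ is the closed ball, $B_r\coloneqq B_r(0)$, and $\mathcal L^d$ is the Lebesgue measure.

\begin{lemma}[measure of the contact set]\label{lem:abp}
Let $\phi\in C(\R^d)$ satisfy $\Delta\phi\le K$ in the sense of distributions, and let $\mu,K>0$. Let $E$ be the set of all points at which $\phi(z)-p\cdot z$ attains its minimum over $B_2$ for some $|p|\le\mu$. If $E\subset B_1$, then $\mathcal L^d(E)\ge(d/K)^d\mathcal L^d(B_\mu)$.
\end{lemma}
\begin{proof}
Let $\phi_j\to\phi$ be mollifications with corresponding sets $E_j$. The set $E$ is compact, and $E_j$ lies in any given neighbourhood of $E$ for large $j$. For such $j$ we have $B_\mu\subset\nabla\phi_j(E_j)$. Moreover, $\D^2\phi_j\ge0$ and hence $\det\D^2\phi_j\le(K/d)^d$ on $E_j$. The area formula and $\limsup_j\mathcal L^d(E_j)\le\mathcal L^d(E)$ prove the claim.
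\end{proof}

Section~\ref{sec:sums} proves the theorem on sums at a finite scale, and Section~\ref{sec:stab} derives the stability estimate. Section~\ref{sec:err} contains the a~posteriori bound and the rates of convergence. Section~\ref{sec:ex} gives examples.

\medskip
Matrices carry the scalar product $A:B$ and the Frobenius norm $|A|$. The trace-free part of a symmetric $d\times d$ matrix is $M^\circ\coloneqq M-(\tr M/d)I$. We write $x=(x',x'')\in\R^d\times\R^{n-d}$. For a function $u$ with values in $[-\infty,\infty)$ that is finite at $x$, the superjet of radius $\rho$ is
\[
J^+_\rho u(x)\coloneqq\{(p,X):u(x+h)\le u(x)+p\cdot h+\tfrac12Xh\cdot h\text{ for all }|h|\le\rho\},
\]
where $X$ is symmetric. The subjet is $J_\rho^-v(y)\coloneqq-J^+_\rho(-v)(y)$. Both sets grow when $\rho$ decreases.

\section{Theorem on sums at a finite scale}\label{sec:sums}

Let $\mathbb S_+$ be the cone of positive semidefinite $d\times d$ matrices and let $\mathbb S_C\coloneqq\{A\in\mathbb S_+:(d-1)|A|^2\le(\tr A)^2\}$. For $\mathbb K\in\{\mathbb S_+,\mathbb S_C\}$ and $0<\delta\le1$, define
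\begin{equation}\label{eq:varrho}
\varrho(\delta)\coloneqq\begin{cases}\exp(-\tfrac12\delta^{-3-3d/2})&\text{if }\mathbb K=\mathbb S_+,\\ \delta^{d+2}&\text{if }\mathbb K=\mathbb S_C.\end{cases}
\end{equation}
In this section, the generic constant $C$ depends only on $n$ and $d$.

\begin{theorem}[theorem on sums at a finite scale]\label{thm:sums}
Let $u,-v:\R^n\to[-\infty,\infty)$ be upper semicontinuous with $u(0)=v(0)=0$ and
\[
u(x)-v(y)\le\tfrac12|x-y|^2\quad\text{for all }x,y\in\R^n.
\]
Given $0<\delta\le1$, set $\rho\coloneqq\varrho(\delta)/8$. Then there exist $x,y\in B_8$ with $u(x)\ge-4$ and $v(y)\le4$, and jets $(p,X)\in J^+_\rho u(x)$ and $(q,Y)\in J^-_\rho v(y)$, such that $|p|+|q|+|X|+|Y|\le C$ and
\begin{equation}\label{eq:matrix}
X':\xi\xi^\top-Y':\zeta\zeta^\top\le8|\xi-\zeta|^2+C\delta|\zeta|^2
\end{equation}
for all $\xi,\zeta\in\R^{d\times m}$ with $\zeta\zeta^\top\in\mathbb K$.
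\end{theorem}

Sup- and inf-convolution reduce the theorem to functions $U,V:\R^d\to\R$ with
\begin{equation}\label{eq:UV}
U+|z|^2\text{ convex},\quad V-|z|^2\text{ concave},\quad-|z|^2\le U\le V\le|z|^2.
\end{equation}

\begin{proposition}[ordered Hessians]\label{prop:core}
Let $U,V$ satisfy \eqref{eq:UV} and let $0<\delta\le1$. There exist $z_1,z_2\in B_2$ and jets $(p,X)\in J^+_{\varrho(\delta)/4}U(z_1)$ and $(q,Y)\in J^-_{\varrho(\delta)/4}V(z_2)$ with
\[
A:(X-Y)\le C\delta\tr A\quad\text{for all }A\in\mathbb K.
\]
\end{proposition}

The proof requires two elementary facts. The first is a form of Ilmanen's insertion lemma, cf.\ \cite{Be}.

\begin{lemma}[insertion and touching]\label{lem:elem}
\begin{enumerate}[wide]
\item[(a)] Let $W_1\le W_2$ be real functions on $\R^d$ such that $W_1$ is convex and $W_2-K|z|^2/2$ is concave. Then some $W\in C^{1,1}(\R^d)$ satisfies $W_1\le W\le W_2$ and $0\le\D^2W\le KI$.
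\item[(b)] Let $U$ be continuous, let $P$ be a quadratic polynomial, and let $\eta>0$. Suppose that $U\le P+\eta s^2$ in $B_s(z_0)$ and $U(z_0)\ge P(z_0)-\eta s^2$. Then $(p,\D^2P+16\eta I)\in J^+_{s/2}U(z_1)$ for some $z_1\in B_{s/2}(z_0)$ and some $p$.
\end{enumerate}
\end{lemma}
\begin{proof}
In (a), take the convex envelope $W(z)\coloneqq\inf\sum_it_iW_2(z_i)$, where the infimum is over all convex combinations $z=\sum_it_iz_i$. Then $W_1\le W\le W_2$. Shifting all $z_i$ by $\pm h$ shows $0\le W(z+h)-2W(z)+W(z-h)\le K|h|^2$.

In (b), let $z_1$ maximize $U-P-8\eta|z-z_0|^2$ over $B_s(z_0)$. Comparison with $z_0$ gives $8\eta|z_1-z_0|^2\le2\eta s^2$, so $B_{s/2}(z_1)\subset B_s(z_0)$.
\end{proof}

For $\mathbb K=\mathbb S_+$, we insert a $C^{1,1}$ function between $U$ and $V$ and look for a contact point and a scale at which it is almost quadratic. The choice of the scale is a square function argument in the spirit of Dorronsoro \cite{Do}.

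\begin{proof}[Proof of Proposition~\ref{prop:core} for $\mathbb K=\mathbb S_+$]
\emph{Step 1: contact set.} The function $\phi\coloneqq V-U+\delta|z|^2$ satisfies $\phi(0)=0$, $\phi\ge\delta|z|^2$, and $\Delta\phi\le6d$. For $|p|\le\delta$, the function $\phi-p\cdot z$ is positive outside $B_1$. Lemma~\ref{lem:abp} with $\mu=\delta$ therefore provides a set $E\subset B_1$ with $\mathcal L^d(E)\ge\delta^d/C$ and the following property. For each $z_0\in E$, there is an affine function $a\le\phi$ in $\R^d$ with $a(z_0)=\phi(z_0)$.

The convex envelope $\Gamma$ of $\phi$ satisfies $\max\{0,a\}\le\Gamma\le\phi$. Apply Lemma~\ref{lem:elem}(a) with $K=6$ to $U+|z|^2\le V+(1+\delta)|z|^2-\Gamma$ and subtract $|z|^2$. This yields a function $w$, independent of $z_0$, with $|w|\le2|z|^2$, $|\D^2w|\le C$, and
\begin{equation}\label{eq:sandwich}
U\le w\le V+\delta|z|^2-a\quad\text{in }\R^d,\text{ with equalities at }z_0.
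\end{equation}

\emph{Step 2: choice of the scale.} Let $\bar w$ be the product of $w$ with a fixed cutoff function that equals one in $B_2$. Let $w_t\coloneqq H_t*\bar w$ with the heat kernel $H_t$. Then $\|w_t-\bar w\|_{L^\infty}\le Ct$ and
\[
\int_0^\infty\|\D^3w_t\|_{L^2}^2\d t=\tfrac12\|\D^2\bar w\|_{L^2}^2\le C.
\]
Set $\Lambda\coloneqq\delta^{-3-3d/2}$. The interval $[e^{-\Lambda}\delta,\delta]$ has measure $\Lambda$ with respect to $\mathrm{d}t/t$, so it contains some $t$ with $t\|\D^3w_t\|_{L^2}^2\le C/\Lambda$. The radius $s\coloneqq\sqrt{t/\delta}$ satisfies $\varrho(\delta)\le s\le1$.

\emph{Step 3: choice of the point.} Jensen's inequality gives $|\D^3w_{2t}|^2\le H_t*|\D^3w_t|^2$. The $L^1$ norm of $z\mapsto\sup_{|e|\le s}H_t(z+e)$ is at most $C(s/\sqrt t)^d=C\delta^{-d/2}$. Hence
\[
\int_{\R^d}s^2\sup_{B_s(z)}|\D^3w_{2t}|^2\d z\le C\delta^{-d/2}\frac{s^2}{t\Lambda}=C\delta^{d+2}.
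\]
Since $\mathcal L^d(E)\ge\delta^d/C$, some $z_0\in E$ satisfies $s|\D^3w_{2t}|\le C\delta$ in $B_s(z_0)$. Let $P$ be the second-order Taylor polynomial of $w_{2t}$ at $z_0$. Then
\[
|w-P|\le Ct+C\delta s^2\le C\delta s^2\quad\text{in }B_s(z_0).
\]
By \eqref{eq:sandwich}, Lemma~\ref{lem:elem}(b) applies with $\eta=C\delta$ to $U$ and $P$, and also to $-V$ and $-P+\delta|z|^2-a$. It provides jets of radius $s/2$ at points of $B_2$ whose matrices satisfy $X-Y\le C\delta I$.
\end{proof}

The proof for $\mathbb K=\mathbb S_C$ builds an elliptic operator from the superjets of $U$. Operators defined by a prescribed set of Hessians also appear in \cite{NV}. We regularize this operator and solve the resulting equation by the contraction argument for Cordes problems \cite{MPS,SS}. The solution has an $H^3$ norm of order $1/\delta$, and this replaces the search for a good scale.

\begin{proof}[Proof of Proposition~\ref{prop:core} for $\mathbb K=\mathbb S_C$]
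The pairs $(0,2I)$ and $(0,-2I)$ are jets of any radius of $U$ and $V$ at the origin. We may therefore assume that $\delta$ is smaller than a constant that depends only on $d$. Set $s\coloneqq\delta^{d+2}$.

\emph{Step 1: an auxiliary operator.} Let $\mathcal A$ be the set of all $X$ such that $(p,X)\in J^+_{s/4}U(z)$ for some $p$ and some $z\in B_2$. Define $\mathcal B$ in the same way with $J^-_{s/4}V$. By \eqref{eq:UV}, $X\ge-2I$ for $X\in\mathcal A$ and $Y\le2I$ for $Y\in\mathcal B$. Set
\[
\mathcal M(N)\coloneqq\frac{\tr N}{d}+\frac{|N^\circ|}{\sqrt{d(d-1)}},\qquad
G(M)\coloneqq\min\Big\{\inf_{X\in\mathcal A}\mathcal M(X-M),\,4-\frac{\tr M}d\Big\}.
\]
Any $A\in\mathbb S_C$ satisfies $|A^\circ|^2\le(\tr A)^2/(d(d-1))$, whence $A:N\le\mathcal M(N)\tr A$. For $Y\in\mathcal B$, the second entry of the minimum in $G(Y)$ is at least $2$. Since $\delta$ is small, it suffices to find
\begin{equation}\label{eq:goal}
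Y\in\mathcal B\quad\text{with}\quad G(Y)\le C\delta.
\end{equation}
We have $G\le0$ on $\mathcal A$. Moreover, $G(M)=H(M)-\tr M/d$ for a function $H$ with
\begin{equation}\label{eq:H}
-2\le H\le4\quad\text{and}\quad|H(M)-H(N)|\le\frac{|M^\circ-N^\circ|}{\sqrt{d(d-1)}}.
\end{equation}

\emph{Step 2: the regularized equation.} Apply Lemma~\ref{lem:elem}(a) to $U+|z|^2\le V+|z|^2$, subtract $|z|^2$, and multiply by a fixed cutoff function that equals one in $B_2$ and is supported in $B_3$. This gives a function $\bar w$ on the torus $\mathbb T\coloneqq(\R/8\mathbb Z)^d$ with $\|\bar w\|_{C^{1,1}}\le C$ and $U\le\bar w\le V$ in $B_2$. For a number $0\le\gamma\le1$ to be chosen, consider
\begin{equation}\label{eq:reg}
\delta^{-1}(w-\bar w)-(1/d+\delta)\Delta w+H(\D^2w)=\gamma\quad\text{a.e.\ in }\mathbb T.
\end{equation}
All constants below are independent of $\gamma$. Fourier series show that $\|\D^2\varphi\|_{L^2}=\|\Delta\varphi\|_{L^2}$ for $\varphi\in H^2(\mathbb T)$, and so $\|(\D^2\varphi)^\circ\|_{L^2}^2=(1-1/d)\|\Delta\varphi\|_{L^2}^2$. Thus \eqref{eq:H} implies
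\begin{equation}\label{eq:MT}
\|H(\D^2\varphi_1)-H(\D^2\varphi_2)\|_{L^2}\le d^{-1}\|\Delta(\varphi_1-\varphi_2)\|_{L^2}.
\end{equation}
The operator $T\coloneqq\delta^{-1}-(1/d+\delta)\Delta$ satisfies $\|T\varphi\|_{L^2}\ge(1/d+\delta)\|\Delta\varphi\|_{L^2}$. Hence $w\mapsto T^{-1}(\delta^{-1}\bar w+\gamma-H(\D^2w))$ is a contraction on $H^2(\mathbb T)$ in the norm $\|T\cdot\|_{L^2}$. Its fixed point $w$ solves \eqref{eq:reg}.

Since $H$ is bounded, $|T(w-\bar w)|\le C$. The maximum principle for $T$ gives the first of the bounds
\begin{equation}\label{eq:bounds}
|w-\bar w|\le C_0\delta,\qquad|\Delta w|\le C,\qquad|\nabla w|\le C
\end{equation}
with $C_0=C_0(d)$. The second follows from \eqref{eq:reg}. The third follows from the second, because the periodic Green's function has an integrable gradient.

Let $w^h\coloneqq w(\cdot+h)-w$ and define $\bar w^h$ likewise. Take the corresponding difference of \eqref{eq:reg} and test it with $-\Delta w^h$. By \eqref{eq:MT},
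\[
\delta\|\Delta w^h\|_{L^2}^2\le\delta^{-1}\int_{\mathbb T}\nabla(\bar w^h-w^h)\cdot\nabla w^h\d z\le\frac{\|\nabla\bar w^h\|_{L^2}^2}{4\delta}\le\frac{C|h|^2}{\delta}.
\]
Therefore $w\in H^3(\mathbb T)$ and
\begin{equation}\label{eq:H3}
\|\D^3w\|_{L^2(\mathbb T)}\le C/\delta.
\end{equation}

\emph{Step 3: contact set.} Regard $w$ as a periodic function on $\R^d$ and set $K\coloneqq C_0+2$. Define
\[
\phi\coloneqq\begin{cases}w-U+K\delta|z|^2&\text{if }w(0)\le0\quad(\text{case }+),\\ V-w+K\delta|z|^2&\text{if }w(0)>0\quad(\text{case }-).\end{cases}
\]
In both cases $\phi(0)\le0$ and $\Delta\phi\le C$, and $\phi\ge\pm(w-\bar w)+K\delta|z|^2$ in $B_2$. Let $E$ be the set from Lemma~\ref{lem:abp} with $\mu=\delta^{3/2}$. Any $z_0\in E$ satisfies $\phi(z_0)\le\delta^{3/2}|z_0|\le\delta^2+\delta|z_0|^2$, whence
\begin{equation}\label{eq:z0}
\pm(w-\bar w)(z_0)+(C_0+1)\delta|z_0|^2\le\delta^2.
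\end{equation}
Together with \eqref{eq:bounds}, this shows $E\subset B_1$. Lemma~\ref{lem:abp} gives $\mathcal L^d(E)\ge\delta^{3d/2}/C$.

\emph{Step 4: a quadratic approximation.} By Fubini's theorem and \eqref{eq:H3}, the integral over $z\in E$ of $\fint_{B_s(z)}|\D^3w|^2$ is at most $C\delta^{-2}$. Hence some $z_0\in E$ satisfies, with $B\coloneqq B_s(z_0)$,
\[
s^2\fint_B|\D^3w|^2\le Cs^2\delta^{-2-3d/2}=C\delta^{2+d/2}.
\]
Let $P$ be the quadratic polynomial for which $w-P$ and its first and second derivatives have mean zero in $B$, and let $N\coloneqq\D^2P$. The Poincar\'e inequality yields
\begin{equation}\label{eq:poinc}
s^{-4}\fint_B|w-P|^2+\fint_B|\D^2w-N|^2\le C\delta^{2+d/2}.
\end{equation}
We have $|\Delta(w-P)|\le C$ by \eqref{eq:bounds}. For $z\in B_{s/2}(z_0)$ and $t\coloneqq\sqrt\delta\,s/2$, the mean value inequality and \eqref{eq:poinc} show
\begin{equation}\label{eq:flat}
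|(w-P)(z)|\le\fint_{B_t(z)}|w-P|+Ct^2\le C\delta^{-d/4}\delta^{1+d/4}s^2+Ct^2\le C\delta s^2.
\end{equation}
Equation \eqref{eq:reg} reads $G(\D^2w)=\gamma-\delta^{-1}(w-\bar w)+\delta\Delta w$. We average it over $B$. The function $G$ is Lipschitz continuous, and the oscillation of $w-\bar w$ in $B$ is at most $Cs\le C\delta^2$. Thus \eqref{eq:bounds} and \eqref{eq:poinc} imply
\begin{equation}\label{eq:mean}
|G(N)-\gamma+\delta^{-1}(w-\bar w)(z_0)|\le C\delta.
\end{equation}

\emph{Step 5: conclusion.} Since $z_0\in E$, there is an affine function $a\le\phi$ in $B_2$ with $a(z_0)=\phi(z_0)$.

In case $+$, this means $U\le w+K\delta|z|^2-a$ in $B_2$ with equality at $z_0$. By \eqref{eq:flat} and Lemma~\ref{lem:elem}(b) on $B_{s/2}(z_0)$, we have $N+C\delta I\in\mathcal A$. Hence $G(N)\le C\delta$. Then \eqref{eq:z0} and \eqref{eq:mean} imply $\gamma\le C_1\delta$ with $C_1=C_1(d)$. We now choose $\gamma\coloneqq2C_1\delta$, which is at most one for small $\delta$. This excludes case $+$.

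In case $-$, we have $V\ge w-K\delta|z|^2+a$ in $B_2$ with equality at $z_0$. The same argument shows $Y\coloneqq N-C\delta I\in\mathcal B$. Now \eqref{eq:z0} and \eqref{eq:mean} give $G(Y)\le\gamma+C\delta$, which is \eqref{eq:goal}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:sums}]
For $z\in\R^d$, define
\[
U(z)\coloneqq\sup_{x\in\R^n}\big(u(x)-|x'-z|^2-|x''|^2\big),\quad V(z)\coloneqq\inf_{y\in\R^n}\big(v(y)+|y'-z|^2+|y''|^2\big).
\]
The hypothesis and $\frac12|x-y|^2\le|x'-z|^2+|y'-z|^2+|x''|^2+|y''|^2$ give $U\le V$. The choice $x=y=0$ gives the remaining bounds in \eqref{eq:UV}, and the convexity properties there are immediate. Since $u(x)\le|x|^2/2$, the supremum is attained. Any maximizer satisfies $-|z|^2\le|x|^2/2-|x-(z,0)|^2$, that is, $|x|\le4|z|$. The same holds for the infimum.

Proposition~\ref{prop:core} provides $(p_0,X_0)\in J^+_{2\rho}U(z_1)$ and $(q_0,Y_0)\in J^-_{2\rho}V(z_2)$. From $X_0\ge-2I$, $Y_0\le2I$, and $\tr(X_0-Y_0)\le C\delta$, we infer $|X_0|+|Y_0|\le C$. Let $x,y\in B_8$ attain $U(z_1)$ and $V(z_2)$. Then $u(x)\ge U(z_1)\ge-4$ and $v(y)\le4$.

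For $h\in\R^n$ and $k\in\R^d$ with $|k|\le2\rho$, we have
\[
u(x+h)\le U(z_1)+p_0\cdot k+\tfrac12X_0k\cdot k+|x'+h'-z_1-k|^2+|x''+h''|^2.
\]
Equality holds for $h=0$ and $k=0$, so $p_0=2(x'-z_1)$. With $p\coloneqq(p_0,2x'')$, it follows that
\[
u(x+h)\le u(x)+p\cdot h+\tfrac12X_0k\cdot k+|h'-k|^2+|h''|^2.
\]
Define the symmetric matrix $X$ by
\[
Xh\cdot h\coloneqq\min_{k\in\R^d}\big(X_0k\cdot k+8|h'-k|^2\big)+2|h''|^2.
\]
The minimizer $k=8(X_0+8I)^{-1}h'$ satisfies $|k|\le2|h|$. Hence $(p,X)\in J^+_\rho u(x)$ and $|p|+|X|\le C$.

The same computation for $v$ with $k=h'$ shows $q_0=-2(y'-z_2)$ and $(q,Y)\in J^-_\rho v(y)$ for $q\coloneqq(q_0,-2y'')$ and $Y\coloneqq\operatorname{diag}(Y_0,-2I)$. Finally, use the definition of $X$ for each column of $\xi$, with $k$ the corresponding column of $\zeta$. This gives
\[
X':\xi\xi^\top-Y':\zeta\zeta^\top\le8|\xi-\zeta|^2+(X_0-Y_0):\zeta\zeta^\top,
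\]
and Proposition~\ref{prop:core} concludes the proof of \eqref{eq:matrix}.
\end{proof}

\section{Stability estimate}\label{sec:stab}

Let $\N\subset\overline\Omega$ be a nonempty, locally finite set of nodes. Let $0<r\le1/e$ and $\tau\ge0$. Let $\N^\circ\subset\N\cap\Omega$ be a set of interior nodes that contains every node $y$ with $\dist(y,\partial\Omega)>r$. We abbreviate
\[
\ell\coloneqq\omega(r)+\sqrt\tau.
\]
The following notion is a variant of the $\delta$-viscosity solutions of \cite{CS}.

\begin{definition}[approximate supersolution]\label{def:approx}
A function $v:\N\to\R$, extended by $+\infty$ to $\R^n$, is an approximate supersolution with residual $\eta\ge0$ if
\[
F(y,v(y),q,Y)\ge-\eta-\tau(|q|+|Y|)\quad\text{for all }y\in\N^\circ\text{ and }(q,Y)\in J^-_rv(y).
\]
Approximate subsolutions are defined symmetrically.
\end{definition}

From now on, constants may depend on $n$, $\theta$, the bounds in (A1)--(A2), the norm $\|u\|_{C^{0,\theta}(\overline\Omega)}$, and an upper bound for the modulus of the discrete function. They do not otherwise depend on $\N$, $r$, or $\tau$.

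\begin{theorem}[$L^\infty$ stability]\label{thm:stab}
Assume \textup{(A1)--(A2)}. Let $u\in C^{0,\theta}(\overline\Omega)$ be a bounded viscosity subsolution to $F=0$ in $\Omega$, and let $v$ be a bounded approximate supersolution with residual $\eta$. There are constants $C_*$ and $C$ such that
\[
\sup_\N(u-v)\le\sup_\Sigma(u-v)_++C(\eta+\ell^\theta)
\]
for the boundary layer $\Sigma\coloneqq\{y\in\N:\dist(y,\partial\Omega)\le C_*\ell\}$. The supremum over an empty layer is read as zero. The symmetric estimate holds for a viscosity supersolution $u$ and an approximate subsolution $v$.
\end{theorem}
\begin{proof}
Since $u$ and $v$ are bounded, we may assume that $\eta+\ell^\theta$ is smaller than any prescribed constant. In particular, $\ell\le1$. Choose $\mathbb K\coloneqq\mathbb S_C$ if \eqref{eq:C} holds and $\mathbb K\coloneqq\mathbb S_+$ otherwise. Set
\[
\varepsilon\coloneqq\ell^{2-\theta},\qquad\delta\coloneqq\ell^2,\qquad R\coloneqq8\ell^2,\qquad\rho\coloneqq\varrho(\delta)/8.
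\]
We claim that
\begin{equation}\label{eq:radius}
r\le\ell^2\varrho(\ell^2)=R\rho.
\end{equation}
Under \eqref{eq:C}, this is $r\le\ell^{2d+6}$, which follows from $\omega(r)\le\ell$. Otherwise, $\omega(r)\le\ell$ gives $r\le\exp(-\ell^{-3d-6})$, and we use $\ell^2\ge\exp(-\frac12\ell^{-3d-6})$.

\emph{Step 1: doubling of variables.} Let $\langle x\rangle\coloneqq(1+|x|^2)^{1/2}$ and $0<\lambda,\gamma\le1$. All constants below are independent of $\lambda$ and $\gamma$. By (A1)--(A2), the function $\tilde u\coloneqq u-\lambda\psi-\gamma\langle x\rangle$ is a viscosity subsolution to $F\le-\lambda+C\gamma$. The function
\[
\tilde u(x)-v(y)-\frac{|x-y|^2}{2\varepsilon}
\]
attains its maximum $\mu$ over $\overline\Omega\times\N$ at some point $(\bar x,\bar y)$. Comparison with $(\bar y,\bar y)$ shows $|\bar x-\bar y|^2\le C\varepsilon(|\bar x-\bar y|^\theta+|\bar x-\bar y|)$. Therefore
\begin{equation}\label{eq:double}
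|\bar x-\bar y|\le C\ell\quad\text{and}\quad\mu\le(u-v)(\bar y)+C\ell^\theta.
\end{equation}
The vector $\bar p\coloneqq(\bar x-\bar y)/\varepsilon$ satisfies $|\bar p|\le C\ell^{\theta-1}$.

\emph{Step 2: jets of radius $r$.} Suppose that $\mu>0$ and $\bar y\notin\Sigma$. Extend $\tilde u$ by $-\infty$ outside $\overline\Omega$. The maximality of $(\bar x,\bar y)$ shows that the functions
\begin{align*}
x&\mapsto\varepsilon R^{-2}\big(\tilde u(\bar x+Rx)-\tilde u(\bar x)-R\bar p\cdot x\big),\\
y&\mapsto\varepsilon R^{-2}\big(v(\bar y+Ry)-v(\bar y)-R\bar p\cdot y\big)
\end{align*}
satisfy the hypotheses of Theorem~\ref{thm:sums}. We apply that theorem, undo the scaling, and use \eqref{eq:radius} and $R/\varepsilon=8\ell^\theta$. This yields points $x\in B_{8R}(\bar x)\cap\overline\Omega$ and $y\in B_{8R}(\bar y)\cap\N$, and jets $(p,X)\in J^+_r\tilde u(x)$ and $(q,Y)\in J^-_rv(y)$, with
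\begin{gather}
|p-\bar p|+|q-\bar p|\le C\ell^\theta,\qquad|Y|\le C/\varepsilon,\qquad\tilde u(x)-v(y)\ge-C\ell^\theta,\label{eq:jets}\\
X':\xi\xi^\top-Y':\zeta\zeta^\top\le\varepsilon^{-1}\big(8|\xi-\zeta|^2+C\ell^2|\zeta|^2\big)\quad\text{if }\zeta\zeta^\top\in\mathbb K.\label{eq:jets2}
\end{gather}
The last bound in \eqref{eq:jets} uses $\tilde u(\bar x)-v(\bar y)\geq\mu>0$ and $R|\bar p|+R^2/\varepsilon\le C\ell^\theta$. It implies $|\tilde u(x)|\le C$. By \eqref{eq:double}, we have $|x-y|\le C\ell$. If $C_*$ is large enough, then $x\in\Omega$ and $y\in\N^\circ$.

\emph{Step 3: the equation.} Since $\tau(|q|+|Y|)\le C\ell^2/\varepsilon=C\ell^\theta$, the two viscosity inequalities give
\[
\lambda-C\gamma-\eta-C\ell^\theta\le F(y,v(y),q,Y)-F(x,\tilde u(x),p,X).
\]
The right-hand side is at most the supremum over $\alpha$ and $\beta$ of the sum of the following four terms, in which we omit the controls. By \eqref{eq:jets2} with $\xi=\sigma(x)$ and $\zeta=\sigma(y)$, by \eqref{eq:jets}, and by $c\ge0$,
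\begin{align*}
A(x):X'-A(y):Y'&\le C\ell^2/\varepsilon=C\ell^\theta,\\
b(x)\cdot p-b(y)\cdot q&\le C\ell|p|+C|p-q|\le C\ell^\theta,\\
c(y)v(y)-c(x)\tilde u(x)&=c(y)(v(y)-\tilde u(x))+(c(y)-c(x))\tilde u(x)\le C\ell^\theta,\\
f(x)-f(y)&\le C\ell^\theta.
\end{align*}
Thus $\lambda\le\eta+C_2\ell^\theta+C\gamma$ for some constant $C_2$. We choose $\lambda\coloneqq\eta+(C_2+1)\ell^\theta$, which we may assume to be at most one. This is a contradiction for all small $\gamma$.

Consequently, $\mu\le0$ or $\bar y\in\Sigma$. In both cases, \eqref{eq:double} gives $\mu\le\sup_\Sigma(u-v)_++C\ell^\theta$. Any $y\in\N$ satisfies $(u-v)(y)\le\mu+\lambda\psi(y)+\gamma\langle y\rangle$, and the limit $\gamma\to0$ proves the estimate.

The order of $\inf$ and $\sup$ in $F$ played no role. Hence the symmetric estimate follows from the same argument for $-u$, $-v$, and $-F(x,-s,-p,-M)$.
\end{proof}

\section{A posteriori error estimate and rates of convergence}\label{sec:err}

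\begin{definition}[monotone scheme]\label{def:scheme}
A monotone scheme with stencil radius $r$ and consistency error $\tau$ assigns to every $v:\N\to\R$ a function $S[v]:\N^\circ\to\R$ such that, for all $y\in\N^\circ$,
\begin{enumerate}
\item[(S1)] $S[\varphi](y)\ge S[v](y)$ whenever $\varphi\le v$ in $\N\cap B_r(y)$ and $\varphi(y)=v(y)$;
\item[(S2)] every quadratic polynomial $P$ satisfies
\[
|S[P](y)-F(y,P(y),\nabla P(y),\D^2P)|\le\tau\big(1+|P(y)|+|\nabla P(y)|+|\D^2P|\big).
\]
\end{enumerate}
\end{definition}

No symmetry of the mesh and no convexity of the scheme are required. In this section, we assume (A1)--(A2), and $u\in C^{0,\theta}(\overline\Omega)$ is a bounded viscosity solution to \eqref{eq:pde} that attains the boundary data pointwise. Let $\pi y$ denote a point of $\partial\Omega$ closest to $y$.

\begin{theorem}[error control for inexact solutions]\label{thm:apost}
For any monotone scheme and any bounded $v_h:\N\to\R$,
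\[
\|u-v_h\|_{L^\infty(\N)}\le\sup_{y\in\Sigma}|g(\pi y)-v_h(y)|+C\|S[v_h]\|_{L^\infty(\N^\circ)}+C\ell^\theta.
\]
\end{theorem}
\begin{proof}
We may assume $\ell\le1$. Let $y\in\N^\circ$ and $(q,Y)\in J^-_rv_h(y)$. The associated quadratic polynomial $P$ lies below $v_h$ in $\N\cap B_r(y)$ and equals $v_h$ at $y$. Hence $S[P](y)\ge S[v_h](y)$ by (S1). By (S2), $v_h$ is an approximate supersolution with residual $\eta=\|S[v_h]\|_{L^\infty(\N^\circ)}+C\tau$. In the same way, it is an approximate subsolution. The assertion follows from Theorem~\ref{thm:stab}, from $\tau\le\ell^\theta$, and from $|u(y)-g(\pi y)|\le C\ell^\theta$ for $y\in\Sigma$.
\end{proof}

If $\partial\Omega\neq\emptyset$, an a~priori bound for the boundary term requires a barrier.
\begin{enumerate}
\item[(A3)] The data $g\in C^3(\R^n)$ are bounded. There is $\chi\in C^3(\R^n)$ with $\chi=0$ on $\partial\Omega$ and with $\chi\ge0$ and $L^{\alpha\beta}\chi\ge1$ in $\Omega$. The derivatives of $g$ and $\chi$ of orders one to three are bounded.
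\end{enumerate}

\begin{theorem}[rate of convergence]\label{thm:rate}
Suppose that $\Omega=\R^n$ or that \textup{(A3)} holds. Let $u_h$ be a bounded solution to a monotone scheme, that is, $S[u_h]=0$ in $\N^\circ$ and $u_h=g$ in $\N\setminus\N^\circ$. Then
\[
\|u-u_h\|_{L^\infty(\N)}\le C\big(\omega(r)+\sqrt\tau\big)^\theta
\]
with $\omega$ from \eqref{eq:omega}. The constant may also depend on the bounds in \textup{(A3)}.
\end{theorem}
\begin{proof}
For $\Omega=\R^n$, this is Theorem~\ref{thm:apost}. Otherwise, we may assume that $r+\tau$ is small. Let $\varphi\coloneqq g-K\chi-\gamma\langle\cdot\rangle$ with $K\ge1$ and $0<\gamma\le1$. The function $u_h-\varphi$ attains its minimum over $\N$ at some node $y$. Suppose that this minimum is negative. Then $y\in\N^\circ$, and Taylor's formula shows
\[
(q,Y)\coloneqq(\nabla\varphi(y),\D^2\varphi(y)-CKrI)\in J^-_ru_h(y).
\]
Conditions (S1)--(S2), $u_h(y)<\varphi(y)$, $c^{\alpha\beta}\ge0$, and (A3) imply
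\[
-CK\tau\le F(y,u_h(y),q,Y)\le C-K+CKr.
\]
This is impossible for a sufficiently large constant $K$. The limit $\gamma\to0$ gives $u_h\ge g-K\chi$, and symmetrically $u_h\le g+K\chi$. Hence $|g(\pi y)-u_h(y)|\le C\ell$ in $\Sigma$, and Theorem~\ref{thm:apost} concludes the proof.
\end{proof}

\section{Examples}\label{sec:ex}

\subsection{Semi-Lagrangian schemes on unstructured meshes}
Let $\Omega=\R^n$, let all coefficients be bounded and Lipschitz continuous, and let $c^{\alpha\beta}\ge c_0>0$. Then \eqref{eq:pde} has a unique bounded viscosity solution. It belongs to $C^{0,\theta}(\R^n)$ for some $\theta>0$ determined by the data, and $\theta=1$ if $c_0$ is sufficiently large \cite{Is,JK}.

Let $\N$ be the set of vertices of any locally finite simplicial mesh with mesh size at most $h\le1/e$, and let $I_h$ be the piecewise affine interpolation. With the columns $\sigma_j^{\alpha\beta}(y)$ of $\sigma^{\alpha\beta}(y)$, extended by zeros to $\R^n$, and a step $k\geq h$, the semi-Lagrangian scheme \cite{DJ} reads
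\begin{align*}
S[v](y)\coloneqq\inf_\alpha\sup_\beta\Big(&-\sum_{j=1}^m\frac{I_hv(y+k\sigma_j^{\alpha\beta})-2v(y)+I_hv(y-k\sigma_j^{\alpha\beta})}{k^2}\\
&-\frac{I_hv(y+k^2b^{\alpha\beta})-v(y)}{k^2}+c^{\alpha\beta}v(y)-f^{\alpha\beta}\Big).
\end{align*}

\begin{corollary}[rates without assumptions on the solution]
For $k\coloneqq h^{(2d+6)/(2d+7)}$, the equation $S[u_h]=0$ has a unique bounded solution, and
\[
\|u-u_h\|_{L^\infty(\N)}\le C\begin{cases}h^{\theta/(2d+7)}&\text{if $d=2$ or, more generally, \eqref{eq:C} holds},\\ |\log h|^{-\theta/(3d+6)}&\text{in all cases.}\end{cases}
\]
\end{corollary}
\begin{proof}
For small $t>0$, the map $v\mapsto v-tS[v]$ is monotone and is a contraction in the maximum norm with factor $1-tc_0$. Its fixed point satisfies $|u_h|\le\sup|f^{\alpha\beta}|/c_0$. Condition (S1) holds with $r=Ck$. Since $|I_hP-P|\le Ch^2|\D^2P|$ for quadratic $P$, condition (S2) holds with $\tau=C(k^2+h^2/k^2)$. Theorem~\ref{thm:rate} applies for small $h$, and the estimate is trivial for the remaining $h$.
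\end{proof}

\subsection{Finite differences and time-dependent problems}
Suppose that $A^{\alpha\beta}=\sum_ea_e^{\alpha\beta}\,e\otimes e$ with bounded coefficients $a_e^{\alpha\beta}\ge0$ and a fixed finite set of lattice directions $e$. Central second differences and upwind first differences then form a monotone scheme with $r+\tau\le Ch$. Under \eqref{eq:C}, Theorem~\ref{thm:rate} gives the rate $h^{\theta/(2d+6)}$. In two space dimensions this is $h^{\theta/10}$, with no condition on the rank of the matrices $A^{\alpha\beta}$.

A Cauchy problem corresponds to $\Omega=\R^d\times(0,\infty)$ with time $x_{d+1}$ and $b^{\alpha\beta}_{d+1}=-1$. We assume $c^{\alpha\beta}\ge c_0>0$, which is achieved by the usual exponential weight in time. For smooth initial data, (A3) holds with $\chi=x_{d+1}$. Since $d$ counts only the diffusive variables, the rates are those of the stationary problem. In particular, they are algebraic for all such problems in two space dimensions.

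\subsection{Branches of the Monge--Amp\`ere equation}
Let $d=n$ and let $\lambda_1(M)\le\dots\le\lambda_n(M)$ be the eigenvalues of $M$. The equations $\lambda_j(\D^2u)=0$ are the elliptic branches of $\det\D^2u=0$. For $1<j<n$, they are degenerate and neither convex nor concave. By the Courant--Fischer formula, $\lambda_j(\D^2u)=f$ is an Isaacs equation with constant matrices $\xi\otimes\xi$, $|\xi|=1$. On a smooth, bounded, uniformly convex domain with smooth data $g$, conditions (A2)--(A3) hold, and $\chi$ is a multiple of a uniformly concave defining function. For Lipschitz $f$, this barrier and comparison with translates show that the solution is Lipschitz continuous. Theorem~\ref{thm:rate} therefore gives the error bound $C(|\log r|^{-1/(3n+6)}+\sqrt\tau)$ for every stable monotone scheme and every branch.

\end{document}
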